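\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\heat}{(\D_t-\Delta)}

\begin{document}

\title[Convexity of ancient mean convex flows]{Convexity of ancient mean convex flows and the Bernstein problem for translators}
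\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haslhofer and Kleiner proved that an ancient mean convex mean curvature flow is convex if it is noncollapsed. Noncollapsing is inherited from compact initial data, but a general ancient solution need not satisfy it.

We prove convexity without assuming noncollapsing, or any bound on curvature or area. A smooth ancient mean convex flow in $\R^N$, $N\le 7$, is convex if and only if the region it sweeps out is convex. When this region is not all of $\R^N$, the same holds in every dimension. The proof consists of: (1) a sheeting theorem, (2) a slab theorem, (3) a curvature estimate that allows collapsing, and (4) a maximum principle on the flat part of a collapsed flow.

As a consequence, every entire translating graph over $\R^n$, $n\le 7$, is convex and noncollapsed, and translating graphs over slabs are convex in all dimensions. For $n=2$ this is due to Spruck and Xiao.
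\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and history}
Singularities of mean curvature flow are modeled on ancient solutions. A basic principle of the mean convex theory is that a flow which has had enough time to evolve becomes convex. This paper is about the scope of that principle.

\noindent\emph{Noncollapsed flows.} White \cite{Whi00,Whi03} and Huisken--Sinestrari \cite{HS99} proved that blowup limits of compact mean convex flows are convex. Haslhofer--Kleiner \cite{HK} made this local. They work with \emph{$\alpha$-Andrews} flows, for which every point admits interior and exterior tangent balls of radius $\alpha/H$, and they show that every ancient $\alpha$-Andrews flow is convex. Their estimates depend on $\alpha$, which in applications comes from the initial hypersurface by a theorem of Andrews \cite{And12}. An ancient solution has no initial hypersurface, and it may be collapsed. Examples are the grim reaper and the ancient pancakes \cite{Wan11,BLT21}.

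\noindent\emph{Convex flows.} Wang \cite{Wan11} proved that a convex ancient flow either sweeps out all of space or stays in a slab. By Brendle--Naff \cite{BN} and Bourni--Langford--Lynch \cite{BLL}, the flows of the first kind are noncollapsed. These results start from convexity. The recent classification of Bamler--Lai \cite{BL} starts instead from a cylindrical blowdown of multiplicity one. Mean convexity alone implies neither hypothesis, as the ancient flows out of a catenoid constructed by Mramor--Payne \cite{MP} show.

\noindent\emph{The Bernstein problem for translators.} The graph of a function $u$ moves by unit vertical translation when
\begin{equation}\label{eq-translator}
\Div\frac{Du}{\sqrt{1+|Du|^2}}=\frac1{\sqrt{1+|Du|^2}}.
\end{equation}
Such a graph is automatically mean convex. Wang \cite{Wan11} showed that convex entire solutions on $\R^n$ are radial for $n=2$, but need not be for $n\ge3$. This leaves the question whether every entire solution is convex. Spruck--Xiao \cite{SX} proved that it is for $n=2$. In higher dimensions, convexity has been obtained under further curvature assumptions such as $2$-convexity \cite{SpS,XY}. Nonconvex entire solutions for $n\ge8$ have been announced by Daskalopoulos, D\'avila, del Pino and Wei, see \cite{CW}. To our knowledge the range $3\le n\le7$ has remained open.

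\subsection{Overview}
The region swept out by a convex flow is convex. We show that this obvious necessary condition is sufficient, always in low dimensions, and in all dimensions if the region is not the whole space (Theorem \ref{thm-main}). This answers the question above for $n\le7$ (Corollary \ref{cor-bernstein}). The two estimates behind the result are the slab theorem (Theorem \ref{thm-slab}) and the curvature estimate (Theorem \ref{thm-curvature}).

\subsection{Notation and terminology}
Let $N=n+1\ge3$, and write $x=(x',x_N)$ and $B_r=B(0,r)$. For a spacetime point $X=(x,t)$ put $P(X,r)=B(x,r)\times(t-r^2,t]$. Constants depend only on $N$, unless we say otherwise.

An \emph{ancient mean convex flow} is a closed smooth domain $\K\subset\R^N\times(-\infty,T)$ whose time slices $K_t$ have smooth nonempty boundaries $M_t$, moving by mean curvature with $H>0$. We write $\M$ for the spacetime track of $M_t$, $\nu$ for the outward normal, and $\la_1$ for the smallest principal curvature. We do not assume that $M_t$ is compact or connected. The slices $K_t$ are nested, and the \emph{swept region} is the open set
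\[
U=\bigcup_{t<T}K_t .
\]
A \emph{slab} is the region between two parallel hyperplanes. The \emph{width} $w\in(0,\infty]$ of the flow is the infimum of the widths of the slabs containing $U$.

The Gaussian density ratio at $X=(x,t)$ is
\[
\Theta(X,r)=\int_{M_{t-r^2}}(4\pi r^2)^{-n/2}e^{-|y-x|^2/4r^2}\,d\HH^n(y).
\]
With the constant $\eps_0$ of the local regularity theorem (A2) in Appendix \ref{app}, the \emph{regularity scale} of $X\in\M$ is
\[
r(X)=\sup\{r:\Theta(X,r)\le1+\eps_0\}.
\]
We measure the thinness of the flow at $X\in\K$ by
\[
\beta(X,r)=\min_{|e|=1}\ \sup_{y\in K_{t-r^2}\cap B(x,r)}|\langle y-x,e\rangle|,\qquad \de(X,r)=\frac{\beta(X,r)}r .
\]
Note that $\beta$ is nondecreasing in $r$. A \emph{blowdown} is a limit of parabolic rescalings about a fixed point, with factors tending to zero. A \emph{double plane} is a static hyperplane of multiplicity two.

\subsection{The convexity theorem}
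Our main result is the following.

\begin{theorem}[Convexity theorem]\label{thm-main}
Let $\K$ be an ancient mean convex flow in $\R^N$ whose swept region $U$ is convex. Assume that one of the following holds:
\begin{enumerate}
\item $U\neq\R^N$;
\item $N\le7$;
\item $N=8$, and $\langle\nu,e\rangle\ge0$ for some fixed unit vector $e$;
\item $|A|\le\Lambda H$ for some $\Lambda<\infty$.
\end{enumerate}
Then $K_t$ is convex for every $t$. Moreover, there are only two possibilities. Either $U$ is a slab and every blowdown is a double plane, or $U=\R^N$, every blowdown is a round shrinking sphere or cylinder, and $\K$ is $\alpha$-Andrews for some $\alpha=\alpha(N)>0$.
\end{theorem}

So for $N\le7$, noncollapsing is a consequence of sweeping out all of space. Applying the theorem to $K_t=\{x_N\ge u(x')+t\}$, for which $\langle\nu,-e_N\rangle>0$, we obtain:

\begin{corollary}[Bernstein problem for translators]\label{cor-bernstein}
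Let $u$ solve \eqref{eq-translator} on a convex open set $D\subseteq\R^n$, $n\ge2$.
\begin{enumerate}
\item If $D=\R^n$ and $n\le7$, then $u$ is convex and its graph is $\alpha$-Andrews.
\item If $D\ne\R^n$ and $u\to+\infty$ at $\D D$, then $D$ is a slab and $u$ is convex. This holds for every $n$.
\end{enumerate}
\end{corollary}

By Theorem \ref{thm-main}, the classification of Bamler--Lai \cite{BL} applies to all the entire solutions in (1). For $n=3$, Corollary \ref{cor-bernstein} and the theorem of Choi--Haslhofer--Hershkovits \cite{CHH} give the complete list. Every entire translating graph in $\R^4$ is a round bowl, the product of $\R$ with a two-dimensional bowl, or one of the oval-bowls of Hoffman--Ilmanen--Mart\'in--White \cite{HIMW}.

\begin{remark}
Conditions (2)--(4) serve only to exclude singular minimal cones as limits. We make no assertion about flows with $U=\R^N$ that satisfy none of them.
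\end{remark}

\subsection{The key estimates}
The first estimate holds in all dimensions. It says that a flow which is thin at all large scales cannot thicken indefinitely as $t\to-\infty$, however slowly.

\begin{theorem}[Slab theorem]\label{thm-slab}
There are $\de_1>0$ and $C<\infty$ with the following property. Let $\K$ be an ancient mean convex flow with convex swept region, and let $X\in\K$. If $\de(X,r)\le\de_1$ for all $r\ge r_0$, and $\de(X,r)\to0$ as $r\to\infty$, then $w\le Cr_0$.
\end{theorem}

For convex flows, a result of this kind is the main step in \cite{Wan11}.

We call a flow with convex swept region \emph{tame} if it satisfies (2), (3) or (4) of Theorem \ref{thm-main}.

\begin{theorem}[Curvature estimate]\label{thm-curvature}
There is $c>0$, depending only on $N$ and, in case (4), on $\Lambda$, such that every tame flow satisfies
\[
r(X)\ge c\min\Big\{\frac1{H(X)},\,w\Big\}\qquad\text{for all }X\in\M .
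\]
\end{theorem}

For $w=\infty$ this has the same conclusion as the curvature estimate of \cite{HK}, with no Andrews constant. The term $w$ is necessary, because $H$ is arbitrarily small on the two ends of the grim reaper.

\subsection{Outline of proofs}
\subsubsection*{Sheeting}
Convexity of $U$ makes the slices $K_t$ minimize area from the outside. We deduce that a thin flow without holes consists of two smooth sheets. White proved this, together with an expanding hole theorem, for the blowups of a compact mean convex flow \cite{Whi00}. His statements do not cover blowdowns of a noncompact flow, so we give a proof, following his strategy.

\subsubsection*{The slab theorem}
A Harnack-type argument shows that the thickness grows more slowly than a small power of the scale. This is not enough, since logarithmic growth would still sweep out all of space. However, holes in a thin flow expand very quickly. So the two sheets extend far beyond the parabolic scale, and the thickness solves the heat equation with errors that are summable over dyadic scales.

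\subsubsection*{The curvature estimate}
If $H(X)r(X)$ is small, we zoom out until the flow is nearly self-similar. A cylinder would force a lower bound on $H(X)$, by a localized maximum principle of the kind used in \cite{BN}. A double plane forces an upper bound on $w$. Once the estimate is known, convexity for $U=\R^N$ follows from the rigidity argument for $\la_1/H$ of \cite{Whi03,HK}.

\subsubsection*{Flows in a slab}
Here the rigidity argument can fail, because the infimum of $\la_1/H$ may be approached where $H\to0$. We show that points with small $H$ are nearly horizontal. A barrier built from $\nu_N$ then shows that these points do not affect the infimum. An improved Kato inequality bounds $|A|/H$ at the remaining points, which removes the restriction on the dimension.

\subsection{Organization of the paper}
Section \ref{sec-limits} treats one-sided minimization and limit flows. Section \ref{sec-sheeting} proves the sheeting theorem and Theorem \ref{thm-slab}. Section \ref{sec-curvature} proves Theorem \ref{thm-curvature}, and Section \ref{sec-convexity} proves Theorem \ref{thm-main}. The results we quote are stated as (A1)--(A6) in Appendix \ref{app}.

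From now on, \emph{flow} means an ancient mean convex flow with convex swept region.

\section{One-sided minimization and limit flows}\label{sec-limits}

\subsection{Three elementary lemmas}

\begin{lemma}[One-sided minimization, cf.\ \cite{Whi00,HK}]\label{lem-min}
For every bounded open set $W$ with Lipschitz boundary,
\[
\HH^n(M_t\cap W)\le\HH^n(\D W\setminus K_t).
\]
In particular, $\HH^n(M_t\cap B(x,r))\le|S^n|r^n$.
\end{lemma}

\begin{proof}
The hypersurfaces $M_s$, $s\le t$, foliate $U\setminus\Int K_t$, and their unit normals satisfy $\Div\nu=H>0$. Let $U'$ be a bounded convex open set with closure in $U$ that contains the compact set $\overline W\cap K_t$. The divergence theorem on $(W\cap U')\setminus K_t$ gives
\[
\HH^n(M_t\cap W)\le\HH^n\big((\D W\cap\overline{U'})\setminus K_t\big)+\HH^n(W\cap\D U').
\]
The nearest point projection to $\overline{U'}$ is $1$-Lipschitz, and it maps $\D W\setminus\overline{U'}$ onto a set containing $W\cap\D U'$. Since $\D W\setminus\overline{U'}$ is disjoint from $K_t$, the lemma follows.
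\end{proof}

\begin{lemma}[Expanding holes, cf.\ \cite{Whi00}]\label{lem-hole}
Suppose that $K_t\cap B_R\subset\{|x_N|\le h\}$ and $K_t\cap B_{2Nh}=\emptyset$. If $t+hR<T$, then $K_{t+hR}\cap B_{R/2}=\emptyset$.
\end{lemma}

\begin{proof}
We may assume $h=1$, $t=0$ and $R>4n$. Put $g(z)=-\log\cos z$, so that $g''=1+g'^2$ and $0\le g<1$ on $[-1,1]$. For $0\le s\le R-4n$ consider
\[
\phi(x,s)=|x'|-g(x_N)-2n-s/2\qquad\text{on }K_s\cap B_R .
\]
Initially $\phi>0$, and the set $\{\phi\le0\}$ always lies in $B_{R/2+2}$. At a first zero of $\phi$, the hypersurface $M_s$ is tangent to the level set of $\phi$, and $|x'|\ge2n$. Hence
\[
0\ge(\D_s-\Delta)\phi=-\frac12+1-\frac{n-1}{|x'|}>0,
\]
which is absurd. So $\phi>0$ at $s=R-4n$, and the claim follows by nestedness.
\end{proof}

\begin{lemma}[Lower bound for $H$]\label{lem-H}
If $(x,t)\in\M$ and $H\ge h$ on $M_{t-r^2}\cap B(x,2Nr)$, then $H(x,t)\ge h/(2n+1)$.
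\end{lemma}

\begin{proof}
Normalize to $(x,t)=(0,0)$ and $r=1$. The function $\phi=1-|x|^2-2nt$ satisfies $\heat\phi=0$, while $\heat H=|A|^2H\ge0$. Compare $H$ with $h\phi/(2n+1)$ on the compact set $\{\phi\ge0,\ -1\le t\le0\}$.
\end{proof}

\subsection{Limit flows}
Let $\K^j$ be flows defined for $t<T_j$, with $T_j\to T\in(-\infty,\infty]$. By Lemma \ref{lem-min} and (A1), after passing to a subsequence their area measures converge to an integral Brakke flow $\mu=\{\mu_t\}_{t<T}$. We may also assume that $\K^j$ and $\M^j$ converge in the local Hausdorff sense to closed sets $\K$ and $S$. We call $(\mu,\K)$ a \emph{limit flow}, and we identify Brakke flows that agree at almost every time. By a diagonal argument, limits of translated and rescaled limit flows are again limit flows.

The slices $K_t$ of a limit flow are nested. Every point of $S$ has Gaussian density at least one, so $S$ is the spacetime support of $\mu$. The complement of $S$ is the disjoint union of the open sets
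\[
I=\K\setminus S,\qquad O=\{t<T\}\setminus\K .
\]
For large $j$, a compact subset of $I$ lies in $\K^j$, and a compact subset of $O$ is disjoint from $\K^j$. Thus Lemma \ref{lem-min} gives
\begin{equation}\label{eq-min}
\mu_t(W)\le\HH^n(\D W\setminus I_t).
\end{equation}
Near a point of density one, the convergence is smooth with multiplicity one by (A2), and $\K$ occupies exactly one side of $S$.

A limit flow is \emph{static} if $\mu_t=V$ for a stationary varifold $V$. It is \emph{self-similar} if $T\ge0$ and $\mu_t=\sqrt{-t}\,V$ for $t<0$. In both cases we call $V$ the \emph{profile}. A tangent cone to a profile is the profile of a static limit flow with $T=\infty$. We call every nonzero cone that is such a profile a \emph{limit cone}.

\begin{lemma}[Smooth pieces]\label{lem-smooth}
Let $V$ be the profile of a static limit flow, and let $\Sigma$ be a connected open subset of $\spt V$ that is a smooth two-sided hypersurface. Then the multiplicity $\theta$ of $V$ on $\Sigma$ equals the number of sides of $\Sigma$ that lie in $O$. Moreover, $\Sigma$ is stable.
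\end{lemma}

\begin{proof}
The multiplicity is constant by the constancy theorem. Applying \eqref{eq-min} to thin neighborhoods of pieces of $\Sigma$ shows that $\theta$ is at most the number of sides in $O$. If $\theta=1$, exactly one side lies in $O$, by smooth convergence. This proves the first assertion.

Let $\nu$ point into $O$. Let $\phi\ge0$ be supported in the interior of a compact smooth domain $\Omega\subset\Sigma$, and let $\Omega_\eps$ be the normal graph of $\eps\phi$ over $\Omega$. Apply \eqref{eq-min} to
\[
W=\{x+s\nu:\ x\in\Int\Omega,\ -\sigma<s<\eps\phi(x)+\sigma\}
\]
and let $\sigma\to0$. This gives $\theta|\Omega|\le|\Omega_\eps|+(\theta-1)|\Omega|$. So the second variation is nonnegative for $\phi\ge0$, and hence for all $\phi$.
\end{proof}

In particular, a planar profile has multiplicity one or two, and for a double plane $K_t$ is the plane itself.

\begin{lemma}[Cones with a large spine]\label{lem-cones}
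A limit cone that is invariant under an $(n-2)$-dimensional space of translations is a hyperplane. Consequently, if $V$ is a profile, then the points of $\spt V$ with no planar tangent cone form a set of dimension at most $n-3$.
\end{lemma}

\begin{proof}
First let the cone be $\Gamma\times\R^{n-1}$, where $\Gamma\subset\R^2$ is a finite union of rays. By Lemma \ref{lem-smooth}, some sector of $\R^2\setminus\Gamma$ lies in $O$. Suppose that its angle is $\omega<\pi$, and that its bounding rays have multiplicities $\theta_1,\theta_2$. Take the triangle spanned by the unit vectors along these rays, and apply \eqref{eq-min} to the product of its $\sigma$-neighborhood with a cube of side $L$. Dividing by $L^{n-1}$ and letting $L\to\infty$ and then $\sigma\to0$, we get
\[
\theta_1+\theta_2\le2\sin(\omega/2)+(\theta_1-1)+(\theta_2-1),
\]
which is false. So all rays lie in a closed halfplane, and stationarity forces $\Gamma$ to be a line.

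Next let the cone be $C_0\times\R^{n-2}$. The link of $C_0$ is a stationary network of geodesic arcs in $S^2$. By the first case it has no junctions, so it is a great circle. The last assertion now follows from (A3).
\end{proof}

A self-similar profile is stationary for the Gaussian area. Testing with the vector field $e_N$ gives $\int x_Ne^{-|x|^2/4}\,dV=0$. Hence:
\begin{equation}\label{eq-halfspace}
\text{a nonzero self-similar profile in $\{x_N\le0\}$ is the plane $\{x_N=0\}$.}
\end{equation}

\section{Sheeting and consequences}\label{sec-sheeting}

All results of this section hold in every dimension.

\subsection{Thin eternal limit flows}

\begin{proposition}\label{prop-eternal}
There is $\de_0\in(0,\frac1{8N})$ with the following property. Let $(\mu,\K)$ be a limit flow with $T=\infty$ and entropy at most $2$. Suppose that $K_\infty=\bigcap_tK_t$ is nonempty, and that for every $r\ge1$ the set $K_0\cap B_r$ lies in a slab $\{|\langle x,e_r\rangle|\le\de_0r\}$ with $|e_r|=1$. Then either $K_t$ is a fixed hyperplane for all $t$, or the approximating flows satisfy $|A|\to0$ locally uniformly.
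\end{proposition}

\begin{proof}
\emph{Step 1. $K_\infty$ contains a hyperplane.}

Let $B$ be a ball. For a smooth flow, $\int_{t_1}^{t_2}\int_{M_t\cap B}H$ is the volume of $(K_{t_1}\setminus K_{t_2})\cap B$. So for $\phi\ge0$ supported in $B$, the quantity $\int_{M_t}\phi+\sup|\nabla\phi|\cdot|K_t\cap B|$ is nonincreasing. After passing to a subsequence, the volumes $|K^j_t\cap B|$ converge to a bounded monotone function of $t$. It follows that $\mu_t$ has a limit $V$ as $t\to\infty$. It also follows that the first variation in $B$, integrated over $[t,t+1]$, tends to zero. Thus $V$ is the profile of a static limit flow with slices $K_\infty$. It is nonzero because $\emptyset\ne K_\infty\ne\R^N$.

If a tangent cone of $V$ is a double plane, then $V$ is that plane, since the entropy is at most $2$. Otherwise, by Lemmas \ref{lem-smooth} and \ref{lem-cones}, $V$ is a smooth stable hypersurface away from a closed set of dimension at most $n-3$. For small $\de_0$ we can then apply (A4) at arbitrarily large scales, so $V$ is flat. In both cases $K_\infty$ contains a hyperplane. We take it to be $P=\{x_N=0\}$.

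\emph{Step 2. Every tangent flow at a point of $S\cap(P\times\R)$ is $P$, with multiplicity one or two.}

Let $V'$ be the profile of such a tangent flow, and $\K'$ its domain, so that $P\subset K'_t$. If a tangent cone of $V'$ is a double plane, then the tangent flow is a double plane by (A1), and it must be $P$.

Otherwise $V'$ is smooth with multiplicity one away from a closed set of dimension at most $n-3$. Its regular part bounds $K'_{-1}\supset P$. So wherever it meets $P$ it lies locally on one side of $P$, and then it coincides with $P$ locally by the strong maximum principle. Hence the regular points with $x_N>0$ form a union $\Sigma$ of components of the regular part. On $\Sigma$ we have
\[
\Delta x_N-\tfrac12\langle x,\nabla x_N\rangle=-\tfrac12x_N .
\]
The singular set has codimension at least three, so we may integrate this identity against $e^{-|x|^2/4}$ without boundary terms. We get $\int_\Sigma x_Ne^{-|x|^2/4}=0$, so $\Sigma=\emptyset$. The same applies below $P$.

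\emph{Step 3. Splitting the flow.}

Suppose that a point of $S\cap(P\times\R)$ has density two. By (A1), $\mu$ is the double plane $P$ at all earlier times. Then $K_t=P$ for these times, and for all times by nestedness.

So assume that all points of $S\cap(P\times\R)$ have density one. Near such a point, $\K$ is a smooth domain containing $P$, so $O$ lies locally in exactly one of the halfspaces $\{\pm x_N>0\}$. Let $S_\pm$ consist of $S\cap\{\pm x_N>0\}$, together with the points of $S\cap(P\times\R)$ near which $O$ lies in $\{\pm x_N>0\}$. These two sets are closed and disjoint, and their union is $S$. Both are nonempty, because $K_0$ contains no halfspace.

Thus $\mu$ is the sum of two Brakke flows $\mu^\pm$ with supports $S_\pm$. Each has entropy at least one. The entropy is the limit of the density ratios at infinity, so it is additive, and therefore both have entropy one. Hence every point of $S$ has density one, and the convergence is smooth. By (A1), each of $\mu^\pm$ is a plane before any of its points, so the limit is flat.
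\end{proof}

\subsection{The sheeting theorem}

\begin{theorem}[Sheeting, cf.\ \cite{Whi00}]\label{thm-sheeting}
There is $\eps_1>0$ with the following property. Let $\K$ be a flow with $T>4$. Suppose that $K_{-4}\cap B_4\subset\{|x_N|\le\eps_1\}$, and that $K_4$ meets $B(y,\eps_1)$ for every $y\in B_4$ with $y_N=0$. Then for $|t|\le1$,
\[
K_t\cap B_2\cap\{|x'|\le1\}=\{u_-(x',t)\le x_N\le u_+(x',t)\},
\]
where $u_-<u_+$ are smooth and $|Du_\pm|\le1$.
\end{theorem}

\begin{proof}
Let $\K^j$ satisfy the hypotheses with $\eps_j\to0$ in place of $\eps_1$, and put $P=\{x_N=0\}$. Applying \eqref{eq-min} to thin boxes, we see that every limit satisfies
\begin{equation}\label{eq-two}
\mu_t\le2\,\HH^n|_P\qquad\text{in }B_4,\ t>-4 .
\end{equation}
It suffices to bound the curvature on $B_2\times[-2,2]$. Indeed, $M^j_t$ then converges smoothly to $P$. The number of sheets is positive by hypothesis and at most two by \eqref{eq-two}. It is even, because the regions above and below the sheets lie outside $K^j_t$.

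Suppose that the curvature is unbounded. By point selection there are $X_j=(x_j,t_j)\in\M^j\cap(B_{5/2}\times[-\frac52,2])$ such that $s_j=|A|(X_j)^{-1}\to0$ and $|A|\le2/s_j$ on $P(X_j,s_j)$. Put
\[
r_j=\inf\{r:\de(X_j,r')\le\de_0\text{ for all }r'\in[r,1]\},\qquad\varrho_j=\max\{2r_j,s_j\}.
\]
Since $\de(X_j,r)\le2\eps_j/r$ for $r\le1$, we have $\varrho_j\to0$.

We claim that $K^j_3$ meets $B(x_j,2N\de_0\varrho_j)$ for large $j$. Let $r\in[\varrho_j,1]$. If $B(x_j,2N\de_0r)$ is disjoint from the flow at some time $t\ge3$, then by Lemma \ref{lem-hole} so is $B(x_j,r/2)$ at time $t+\de_0r^2$. As $r/2\ge2N\de_0\cdot2r$, we can repeat this with $2r$ in place of $r$. If the claim failed, we would find $K^j_4\cap B(x_j,\frac14)=\emptyset$, contrary to the hypothesis.

Now translate $X_j$ to the origin, rescale by $\varrho_j^{-1}$, and pass to a limit flow. It has $T=\infty$. Its entropy is at most $2$, by \eqref{eq-two} and monotonicity. By the claim and the choice of $r_j$, Proposition \ref{prop-eternal} applies. Since $\varrho_j|A|(X_j)\ge1$, the limit slices must be a fixed hyperplane.

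If $s_j\le2r_j$ along a subsequence, this gives $\de(X_j,r)\to0$ uniformly for $r\in[r_j/2,2r_j]$, contradicting the definition of $r_j$. If $s_j>2r_j$, the rescaled flows have bounded curvature on $P(0,1)$. They then converge smoothly there to the hyperplane, contradicting $|A|(0)=1$.
\end{proof}

Combining Theorem \ref{thm-sheeting} with Lemma \ref{lem-hole}, we see that a single point of $K_0$ guarantees two sheets on a very large region.

\begin{corollary}[Two sheets]\label{cor-sheets}
There are $\eps_2>0$ and $C<\infty$ with the following property. Let $\K$ be a flow with $0\in K_0$. Suppose that $K_{-R^2}\cap B_R\subset\{|x_N|\le h\}$, where $R\ge100$ and $hR\le\eps_2$. Then for $|x'|\le R/10$ and $-R^2/4\le t\le-\frac1{10}$, the set $K_t\cap B_R$ is the region between two graphs $u_-<u_+$, and
\[
R|Du_\pm|+R^2|D^2u_\pm|+R^2|\D_tu_\pm|\le Ch .
\]
\end{corollary}

\begin{proof}
Let $y_N=0$, $|y|\le R/4$ and $-R^2\le t\le-\eps_2$. Then $K_t$ meets $B(y,2Nh)$. Otherwise Lemma \ref{lem-hole}, applied in $B(y,3R/4)$, would give $0\notin K_0$.

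So for small $\eps_2$, Theorem \ref{thm-sheeting} applies at scale $\frac1{10}$ around every point $(y,t)$ with $y_N=0$, $|y|\le R/5$ and $-R^2/2\le t\le-\frac1{10}$. We obtain two graphical solutions with $|u_\pm|\le h$ and $|Du_\pm|\le1$ on this region. The interior estimates of \cite{EH} and the Schauder estimates give the stated bounds.
\end{proof}

\subsection{Proof of the slab theorem}

\begin{proof}[Proof of Theorem \ref{thm-slab}]
Take $X=(0,0)$ and write $\beta(r)=\beta(X,r)$. Define the Gaussian volume
\[
G(r)=\int_{K_{-r^2}}(4\pi r^2)^{-n/2}e^{-|x|^2/4r^2}\,dx .
\]
It scales like a length, and $G(r)\le Cr$. Put $r_k=2^kr_0$, $b_k=\beta(r_k)$, $d_k=b_k/r_k$ and $G_k=G(r_k)$. Call $k$ a \emph{record} if $d_k\ge d_l$ for all $l\ge k$. Since $d_k\to0$, there are infinitely many records.

Suppose that $k$ is a record. Normalize $r_k=1$ and write $d=d_k$. If $R\ge100$ is a power of two, then $\beta(R)\le Rd$. So when $R^2d\le\eps_2$, after a rotation Corollary \ref{cor-sheets} applies with $h=Rd$, and gives
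\begin{equation}\label{eq-sheets}
|u_\pm|\le Rd,\qquad|Du_\pm|\le Cd,\qquad|D^2u_\pm|+|\D_tu_\pm|\le Cd/R .
\end{equation}
We use this twice, with different choices of $R$.

\emph{Step 1. If $k\ge1$ is a record, then $b_{k-1}\ge0.9\,b_k$ and $G_k\ge cb_k$.}

Here $R$ is a large dimensional constant, and $\de_1$ is small depending on $R$. Let $a_\pm=u_\pm(0,-1)$ and $a=\max\{a_+,-a_-\}$. Since $0\in K_{-1}$, we have $a_-\le0\le a_+$.

The sheets lie within distance $Rd$ of the horizontal plane. So the slabs realizing $\beta(1)=d$ and $\beta(\frac12)\le d$ have normals $e$ with $|\langle e,e_N\rangle|\ge0.99$. In particular $a\le2d$.

Let $p_\pm=Du_\pm(0,-1)$. By \eqref{eq-sheets},
\[
u_\pm(x',t)=a_\pm+\langle p_\pm,x'\rangle+O\big((1+|x'|^2)d/R\big)
\]
for $|x'|\le\sqrt R$ and $-1\le t\le-\frac14$. Using $u_+\ge u_-$ on $|x'|=\sqrt R$, we get $|p_+-p_-|\le Cd/\sqrt R$. Hence
\[
u_\pm=a_\pm+\langle p_+,x'\rangle+O(d/\sqrt R)\qquad\text{for }|x'|\le1,\ -1\le t\le-\tfrac14 .
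\]
It follows that
\[
d=\beta(1)\le a+Cd/\sqrt R,\qquad\beta(\tfrac12)\ge0.99\,\big(a-Cd/\sqrt R\big).
\]
For large $R$ this gives $\beta(\frac12)\ge0.9d$. It also gives $u_+-u_-\ge d/2$ for $|x'|\le1$ and $t=-1$, and so $G(1)\ge cd$.

\emph{Step 2. Every $k\ge0$ is a record, and $d_k\le(5/9)^k\de_1$.}

If $k\ge1$ is a record, then $d_{k-1}\ge1.8\,d_k$ by Step 1, so $k-1$ is a record too. Now use downward induction from arbitrarily large records.

\emph{Step 3. $|G_{k+1}-G_k|\le Cd_k^2r_k$.}

This time let $R\in[d^{-1/4},2d^{-1/4}]$ be a power of two. This is allowed when $\de_1$ is small. By \eqref{eq-sheets}, we have $|\D_tu_\pm-\Delta_{\R^n}u_\pm|\le|Du_\pm|^2|D^2u_\pm|\le Cd^3$. So the thickness $f=u_+-u_-$ solves the heat equation on $\R^n$ up to an error $Cd^3$.

Let $\Phi=(4\pi|t|)^{-n/2}e^{-|x'|^2/4|t|}$. Let $\chi(x')$ be a standard cutoff function, equal to $1$ for $|x'|\le R/20$ and supported in $|x'|<R/10$. Integration by parts gives
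\[
\Big|\frac d{dt}\int f\chi\Phi\,dx'\Big|\le C\big(d^3+e^{-cR^2}\big)\qquad(-4\le t\le-1).
\]
On the sheets $|x_N|\le Rd$. So for $r=1,2$, the value of $\int f\chi\Phi\,dx'$ at $t=-r^2$ differs from $G(r)$ by at most $C((Rd)^3+e^{-cR^2})$. All these errors are bounded by $Cd^2$.

\emph{Step 4. Conclusion.}

By Steps 2 and 3,
\[
G_k\le G_0+Cr_0\sum_{l\ge0}(50/81)^l\le Cr_0 .
\]
By Step 1, $b_k\le Cr_0$ for all $k\ge1$. Thus $K_{-r_k^2}\cap B_{r_k}\subset\{|\langle x,e_k\rangle|\le Cr_0\}$ for some unit vectors $e_k$. These sets increase to $U$. So $U\subset\{|\langle x,e\rangle|\le Cr_0\}$ for any limit point $e$ of $(e_k)$.
\end{proof}

\begin{corollary}\label{cor-slab}
If $U\ne\R^N$, then every blowdown is a double plane and $U$ is a slab. Normalize it to $U=\{|x_N|<1\}$. For each $L\ge10$ there is $r_*(L)<\infty$ such that, for all $(x,t)\in\K$ and $r\ge r_*(L)$, the set $M_{t-r^2}\cap\{y:|y'-x'|\le Lr\}$ consists of two graphs with
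\begin{equation}\label{eq-far}
r|Du_\pm|+r^2|D^2u_\pm|\le C .
\end{equation}
\end{corollary}

\begin{proof}
The convex set $U$ lies in a halfspace. So every blowdown is a plane, by \eqref{eq-halfspace}. If it had multiplicity one, the flow would have entropy one and be flat, contrary to $H>0$. Thus all blowdowns are double planes, and $\de(X,r)\to0$ as $r\to\infty$. By Theorem \ref{thm-slab}, $U$ lies in a slab, which we take to be $\{|x_N|<1\}$.

Translate $(x,t)$ to the origin and rescale by $r^{-1}$. Corollary \ref{cor-sheets} with $R=10L$ and $h=2/r$ gives \eqref{eq-far}. In particular, $U$ projects onto all of $\{x_N=0\}$. A bounded convex function on $\R^n$ is constant, so $U$ is itself a slab.
\end{proof}

\section{The curvature estimate and consequences}\label{sec-curvature}

\subsection{Self-similar limits}
In this section we consider limits of tame flows, with a fixed $\Lambda$ in case (4). Tameness is invariant under isometries and rescaling, so tangent flows and blowdowns of such limits are of the same kind.

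\begin{proposition}\label{prop-shrinkers}
A nonzero self-similar limit of tame flows is a plane of multiplicity one or two, or a round sphere or cylinder of multiplicity one. The convergence is smooth for $t<0$.
\end{proposition}

\begin{proof}
Let $V$ be a profile, and suppose that it has a planar tangent cone at $x$. We first observe that $\spt V$ is smooth near $x$, and that the convergence is smooth there. For multiplicity one this is (A2). For multiplicity two, the approximating flows satisfy the hypotheses of Theorem \ref{thm-sheeting} at a fixed small scale. The two limit sheets are ordered and touch at $x$, so they coincide by the strong maximum principle.

Next we show that every limit cone is a hyperplane. If not, choose a nonplanar one whose spine has the largest possible dimension, and write it as $C_0\times\R^{n-m}$ with $C_0\subset\R^{m+1}$. Tangent cones at points off the spine have larger spines, so they are planar. By the observation, $C_0$ has a smooth embedded link, and the convergence is smooth off the spine. By Lemma \ref{lem-cones} we have $m\ge3$, and by Lemma \ref{lem-smooth} $C_0$ is stable. It suffices to show that each component of the link is an equator, because any two equators meet.

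If $m\le6$, this is Simons' theorem (A5). That settles case (2). In case (4), the inequality $|A|\le\Lambda H$ passes to the limit and gives $A=0$.

It remains to treat case (3) with $m=n=7$. On a component of the link, the limit $f$ of $\langle\nu,e\rangle$ satisfies $f\ge0$ and $\Delta f+|A|^2f=0$. So $f$ is constant, and either $A=0$ or $f=0$. If $f=0$, the cone over this component is invariant under translation by $e$. It is then smooth at its vertex, and hence flat.

Consequently every self-similar profile is smooth, and so is the convergence. A component of multiplicity two is the limit of two mean convex sheets with opposite normals, so it has $H=0$. Thus every component has $H\ge0$, and by (A5) it is a plane, sphere or cylinder. Only planes can have multiplicity two. Any two of these hypersurfaces intersect, so there is just one component.
\end{proof}

The density of any blowdown equals the entropy of the flow, and spheres and cylinders have density at most $\sqrt{2\pi/e}<2$. So there are two alternatives for a tame flow:
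\begin{enumerate}[(i)]
\item The entropy is $2$, and all blowdowns are double planes. Then $\de(X,r)\to0$ as $r\to\infty$, and $w<\infty$ by Theorem \ref{thm-slab}.
\item The entropy is at most $\sqrt{2\pi/e}$, and all blowdowns are spheres or cylinders. Then $U=\R^N$.
\end{enumerate}

\subsection{Proof of the curvature estimate}

\begin{proof}[Proof of Theorem \ref{thm-curvature}]
The flow is not flat, so $0<r(X)<\infty$ by (A2). If the estimate fails, there are tame flows $\K^j$ with $0\in\M^j$ and
\[
r(0)=1,\qquad H(0)\to0,\qquad w_j\to\infty .
\]
Pass to a limit flow. It satisfies $\Theta(0,2)\ge1+\eps_0$, so its blowdown is not a plane of multiplicity one. Now rescale the $\K^j$ by factors that tend to zero sufficiently slowly. We may then assume that they converge to this blowdown, while still $H(0)\to0$ and $w_j\to\infty$. We apply Proposition \ref{prop-shrinkers}.

Suppose that the limit is a sphere or a cylinder. By smooth convergence, $H\ge c$ on $M^j_{-1}\cap B_{2N}$ for large $j$. Lemma \ref{lem-H} then contradicts $H(0)\to0$.

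Suppose that the limit is a double plane. Then $\Theta_j(0,r)\to2$ for every $r>0$, so $\K^j$ satisfies alternative (i) for large $j$. Let $\varrho_j\ge1$ be arbitrary. By monotonicity, any limit of the rescalings of $\K^j$ by $\varrho_j^{-1}$ has $\Theta(0,\cdot)\equiv2$. It is therefore self-similar, and hence a double plane. This shows that $\sup_{r\ge1}\de_j(0,r)\to0$. Theorem \ref{thm-slab} gives $w_j\le C$, again a contradiction.
\end{proof}

\subsection{A rigidity lemma}
For $h\ge0$, let $q(h)\in[0,\infty]$ be the infimum of all $q\ge0$ such that $\la_1\ge-qH$ on $\M\cap\{H\ge h\}$.

\begin{lemma}\label{lem-rigid}
Let $\K$ be tame, and let $h\ge0$, with $h>0$ if $w<\infty$. Then $q(h)<\infty$. If $\la_1\ge-q(h)H$ on all of $\M$, then $q(h)=0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-curvature}, there is $c'>0$ such that $r(X)\ge c'/H(X)$ on $\{H\ge h\}$. So $q(h)<\infty$, by (A2).

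Suppose that $q(h)>0$, and choose $X_j\in\{H\ge h\}$ with $(\la_1/H)(X_j)\to-q(h)$. Translate $X_j$ to the origin and rescale so that $H(0)=1$. By (A2), a subsequence converges smoothly in a fixed parabolic ball. On the limit, $\la_1/H$ attains a negative minimum at the origin. This contradicts (A6).
\end{proof}

\section{Flows in a slab and the convexity theorem}\label{sec-convexity}

In the first three subsections, $\K$ is a fixed flow with $U=\{|x_N|<1\}$, in any dimension. We do not assume that it is tame. Its entropy is $2$, by Corollary \ref{cor-slab}.

\subsection{Slow points are flat}

\begin{proposition}\label{prop-slow}
There is $h_0>0$ such that $|A|\le1$ and $|\nu_N|\ge\frac12$ at all points of $\M$ with $H\le h_0$.
\end{proposition}

\begin{proof}
Let $X_j\in\M$ with $H(X_j)\to0$. We show that $|A|(X_j)\to0$ and $|\nu_N|(X_j)\to1$ along a subsequence. Translate $X_j$ to the origin and pass to a limit flow $(\mu,\K^\infty)$.

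\emph{Step 1. The limit is not a double plane at all sufficiently negative times.}

Otherwise $K^\infty_t$ would lie in a plane for all $t$, and $\beta(X_j,r)\to0$ for each fixed $r$. We also have $\de(X_j,r)\le2/r$ for all $r$. So for any $r_0>0$, Theorem \ref{thm-slab} would apply at $X_j$ for large $j$. This would give $w\le Cr_0$, whereas $w=2$.

\emph{Step 2. One of the two sheets is a static plane in the distant past.}

By Corollary \ref{cor-slab}, there is $t_*<0$ such that the flows consist of two graphs on the region $\{t\le t_*,\ |x'|\le10N\sqrt{|t|}\}$. These converge smoothly to two limit sheets with $H\ge0$.

If both limit sheets had $H>0$ throughout the slice $t=2t_*$, then Lemma \ref{lem-H} would contradict $H(X_j)\to0$. So on one of them, say the upper one, $H$ vanishes at a point at time $t_1=2t_*$ with $|x'|\le2N\sqrt{|t_1|}$. (Only this part of the slice enters Lemma \ref{lem-H}.) By the strong maximum principle, that sheet is static for $t\le t_1$. By \eqref{eq-far}, it is part of a horizontal plane $P$. By nestedness, all slices $K^\infty_t$ lie below $P$.

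\emph{Step 3. For $t<t_1$, the limit consists of two distinct horizontal planes.}

By \eqref{eq-halfspace}, every tangent flow at a point of $S\cap(P\times\R)$ is $P$, with multiplicity one or two. Multiplicity two is impossible, by (A1) and Step 1. So near each such point, $S$ is a smooth flow lying below $P$. By the strong maximum principle, it coincides with $P$ in a backward parabolic neighborhood.

For $t\le t_1$, the set $S_t\cap P$ is therefore open, closed and nonempty in $P$. Hence $\mu_t=\HH^n|_P+\mu_t'$ for $t<t_1$, where $\mu'$ is a Brakke flow whose support is disjoint from $P$. It contains the lower sheet and has entropy at most one. So it is a static plane $P'$, which must be horizontal.

\emph{Step 4. Conclusion.}

By avoidance and monotonicity, $\mu_t\le\HH^n|_{P\cup P'}$ for all $t<0$. So there is $r>0$ with $\Theta(X_j,r)\le1+\eps_0$ for large $j$. By (A2), the flows converge smoothly to a horizontal plane in a parabolic ball centered at $X_j$.
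\end{proof}

\subsection{The curvature ratio at fast points}
We need an improved Kato inequality, as in \cite{SSY}. Put $\gamma=\frac2{n+1}$. Wherever $A\ne0$,
\begin{equation}\label{eq-kato}
|\nabla A|^2\ge(1+\gamma)\big|\nabla|A|\big|^2-2|\nabla H|^2 .
\end{equation}
To see this, diagonalize $A=(h_{ij})$, and put $E=\sum_{i,k}h_{iik}^2$ and $E'=\sum_{i\ne k}h_{iik}^2$. Then $|\nabla|A||^2\le E$, and $|\nabla A|^2\ge E+2E'$ by the Codazzi equations. From $h_{kkk}=\nabla_kH-\sum_{i\ne k}h_{iik}$ and the Cauchy--Schwarz inequality we get $E\le(n+1)E'+n|\nabla H|^2$. These three inequalities imply \eqref{eq-kato}.

\begin{proposition}\label{prop-fast}
We have $|A|\le\Lambda H$ on $\{H\ge h_0\}$, where $\Lambda=\max\{h_0^{-1},2\gamma^{-1/2}\}$.
\end{proposition}

\begin{proof}
Fix $X_0=(x_0,t_0)\in\M$ with $H(X_0)\ge h_0$. For small $\sigma>0$ and large $R$, put
\[
\phi=1-\frac{|x-x_0|^2+t_0-t}{R^2},\qquad F=\frac{\phi\,|A|}{H^{1+\sigma}} .
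\]
Consider a point where $F$ attains its maximum over the compact set $\M\cap\{\phi\ge0,\ t\le t_0,\ H\ge h_0\}$. If $|A|\le\Lambda H$ at this point, then $\max F\le\Lambda h_0^{-\sigma}$.

Otherwise $H>h_0$ there, by Proposition \ref{prop-slow}. Hence $\nabla F=0$ and $\heat\log F\ge0$. Let $a=\nabla\log|A|$ and $b=\nabla\log H$. The evolution equations for $A$ and $H$ give
\begin{align*}
\heat\log|A|&=|A|^2-|A|^{-2}|\nabla A|^2+2|a|^2,\\
\heat\log H&=|A|^2+|b|^2 .
\end{align*}
Using \eqref{eq-kato} and $2H^2/|A|^2\le\gamma/2$, we obtain
\[
0\le-\sigma|A|^2+(1-\gamma)|a|^2-\Big(1-\frac\gamma2\Big)|b|^2+\frac C{R^2\phi^2}.
\]
Since $a=(1+\sigma)b-\nabla\log\phi$, for small $\sigma$ we have
\[
(1-\gamma)|a|^2\le\Big(1-\frac\gamma2\Big)|b|^2+\frac C{R^2\phi^2}.
\]
Thus $\sigma\phi^2|A|^2\le C/R^2$ at the maximum point. In either case,
\[
F(X_0)\le\max\Big\{\Lambda h_0^{-\sigma},\ \frac C{\sqrt\sigma\,R\,h_0^{1+\sigma}}\Big\}.
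\]
Let $R\to\infty$, and then $\sigma\to0$.
\end{proof}

\subsection{The maximum principle at slow points}
By Proposition \ref{prop-fast}, $q=q(h_0)$ is finite. The barrier in the next proof is in the spirit of the interior curvature estimate of Ecker--Huisken \cite{EH}.

\begin{proposition}\label{prop-barrier}
We have $\la_1\ge-qH$ on all of $\M$.
\end{proposition}

\begin{proof}
Fix $X_0=(x_0,t_0)\in\M$ with $H(X_0)<h_0$, and fix $\eps>0$ and $L\ge10$. For $t_1<t_0$ put $R=L\sqrt{t_0-t_1}$, and consider the compact set
\[
Z=\M\cap\{t_1\le t\le t_0,\ |x-x_0|\le R,\ H\le h_0\}.
\]
On $Z$, the function $v=|\nu_N|$ satisfies $\frac12\le v\le1$ and $\heat v=|A|^2v$. Define
\[
\psi=\eps+\frac{100}{R^2}\big(|x-x_0|^2+(2n+1)(t-t_1)\big),\qquad\Psi=\psi^{1/4}\big(v-\tfrac14\big)^{3/4}.
\]
Then $\heat\psi>0$. The function $(y,z)\mapsto y^{1/4}z^{3/4}$ is concave and increasing in each variable, so
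\[
\heat\Psi>\frac34\,\frac v{v-\frac14}\,|A|^2\Psi\ge|A|^2\Psi .
\]
In an evolving orthonormal frame, $\heat A=|A|^2A$. Hence the tensor $Q=A+(qH+\Psi)\operatorname{Id}$ satisfies
\begin{equation}\label{eq-Q}
\heat Q>|A|^2Q\qquad\text{on }Z .
\end{equation}

We check that $Q>0$ on the parabolic boundary of $Z$. Where $H=h_0$, this follows from the definition of $q$. Where $|x-x_0|=R$, we have $\Psi>1\ge|A|$. Where $t=t_1$, we have $\Psi\ge\eps^{1/4}/4$, and this exceeds $|A|$ by \eqref{eq-far} if $t_1$ is sufficiently negative.

By \eqref{eq-Q}, $Q$ cannot acquire a first null vector at any other point of $Z$. So $Q(X_0)>0$, and therefore
\[
(\la_1+qH)(X_0)\ge-\big(\eps+100(2n+1)L^{-2}\big)^{1/4}.
\]
Let $\eps\to0$ and $L\to\infty$.
\end{proof}

\subsection{Proof of the convexity theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\emph{Step 1. $\la_1\ge0$.}

If $U=\R^N$, the flow is tame by hypothesis, and $w=\infty$. Lemma \ref{lem-rigid} with $h=0$ gives $\la_1\ge0$.

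If $U\ne\R^N$, then $U$ is a slab and all blowdowns are double planes, by Corollary \ref{cor-slab}. By Proposition \ref{prop-barrier}, $\la_1\ge-q(h_0)H$ everywhere. So $|A|/H$ is bounded, and the flow is tame. Lemma \ref{lem-rigid} gives $q(h_0)=0$.

\emph{Step 2. $K_t$ is convex.}

By Step 1, every component of every slice is convex. Let $x,y\in K_t$. The segment $[x,y]$ lies in $U$, and hence in $K_s$ for very negative $s$. The set of times $s\le t$ with $[x,y]\subset K_s$ is closed.

If $s<t$ is such a time, then $x$ and $y$ are interior points of the same convex component of $K_s$. So $[x,y]\subset\Int K_s$, and the inclusion persists for slightly later times. Therefore $[x,y]\subset K_t$.

\emph{Step 3. Noncollapsing when $U=\R^N$.}

Alternative (i) of Section \ref{sec-curvature} is excluded, so all blowdowns are spheres or cylinders. By Step 1 we have $|A|\le H$. So Theorem \ref{thm-curvature} gives $r(X)\ge c/H(X)$ with $c=c(N)$. By (A2), $M_t$ is a single graph with curvature at most $CH(X)$ in a ball of radius $c/H(X)$ about $x$. This yields an interior tangent ball of radius $\alpha(N)/H(X)$. Exterior tangent balls of every radius exist by convexity.
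\end{proof}

\appendix

\section{Background results}\label{app}

All flows below have the area bound of Lemma \ref{lem-min}.

\medskip\noindent\textbf{(A1) Compactness and monotonicity} \cite{Ilm,Hui90,Whi97}. A sequence of integral Brakke flows has a subsequence that converges to an integral Brakke flow. Supports of Brakke flows satisfy the avoidance principle. The ratio $\Theta(X,r)$ is nondecreasing in $r$. Its limit as $r\to0$ is the density at $X$. Its limit as $r\to\infty$ is independent of $X$ and equals the entropy, that is, the supremum of all density ratios. Tangent flows and blowdowns are self-similar. If $\Theta(X,\cdot)$ is constant, then before the time of $X$ the flow is self-similar about $X$ and coincides with its tangent flow there.

\medskip\noindent\textbf{(A2) Local regularity} \cite{Whi05}. There are $\eps_0,c>0$ and $C_\ell<\infty$ with the following property. If $X$ is a point of a smooth flow and $\Theta(X,r)\le1+\eps_0$, then in $P(X,cr)$ the flow is a single graph with $|\nabla^\ell A|\le C_\ell r^{-\ell-1}$. If a limit of smooth flows has density one at a point, then the convergence is smooth with multiplicity one in a spacetime neighborhood of that point.

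\medskip\noindent\textbf{(A3) Stratification} \cite{Whi97,AA}. For an integral varifold with locally bounded mean curvature, the points at which no tangent cone is invariant under a $(k+1)$-dimensional space of translations form a set of Hausdorff dimension at most $k$. A stationary integral $1$-varifold in $S^2$ is a finite network of geodesic arcs.

\medskip\noindent\textbf{(A4) Stable hypersurfaces} \cite[Thm.\ 1]{SS}. There is $\de>0$, depending only on $n$ and the area bound, with the following property. Let $\Sigma$ be an embedded two-sided stable minimal hypersurface in $B_r$ with $\HH^{n-2}((\overline\Sigma\setminus\Sigma)\cap B_r)=0$ and $\Sigma\subset\{|x_N|\le\de r\}$. Then in $B_{r/4}$, the closure $\overline\Sigma$ is a finite union of smooth graphs with $|A|\le C/r$.

\medskip\noindent\textbf{(A5) Cones and shrinkers.} A stable minimal hypercone in $\R^{m+1}$, $2\le m\le6$, with smooth link is a hyperplane \cite{Sim}. A connected, smooth, complete, embedded self-shrinker in $\R^{n+1}$ with polynomial volume growth and $H\ge0$ is $S^k_{\sqrt{2k}}\times\R^{n-k}$ for some $0\le k\le n$, up to rotation, where $k=0$ stands for the hyperplane \cite{Hui93}, \cite[Thm.\ 0.17]{CM}. For $k\ge1$ its density lies in $(1,\sqrt{2\pi/e}\,]$ \cite{Sto}.

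\medskip\noindent\textbf{(A6) The strong maximum principle} \cite[App.\ A]{Whi03}, \cite[App.\ A]{HK}. Suppose that a smooth flow has $H>0$ in $P(X,r)$, and that $\la_1/H$ attains its minimum over $P(X,r)$ at $X$. Then this minimum is nonnegative.

\begin{thebibliography}{HIMW19}

\bibitem[AA76]{AA} W.~Allard and F.~Almgren. The structure of stationary one dimensional varifolds with positive density. \emph{Invent. Math.} 34, 1976.

\bibitem[And12]{And12} B.~Andrews. Noncollapsing in mean-convex mean curvature flow. \emph{Geom. Topol.} 16, 2012.

\bibitem[BL25]{BL} R.~Bamler and Y.~Lai. Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture. arXiv:2512.24524.

\bibitem[BLL23]{BLL} T.~Bourni, M.~Langford, and S.~Lynch. Collapsing and noncollapsing in convex ancient mean curvature flow. \emph{J. Reine Angew. Math.} 801, 2023.

\bibitem[BLT21]{BLT21} T.~Bourni, M.~Langford, and G.~Tinaglia. Collapsing ancient solutions of mean curvature flow. \emph{J. Differential Geom.} 119, 2021.

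\bibitem[BN24]{BN} S.~Brendle and K.~Naff. A local noncollapsing estimate for mean curvature flow. \emph{Amer. J. Math.} 146, 2024.

\bibitem[CHH23]{CHH} K.~Choi, R.~Haslhofer, and O.~Hershkovits. Classification of noncollapsed translators in $\R^4$. \emph{Camb. J. Math.} 11, 2023.

\bibitem[CM12]{CM} T.~Colding and W.~Minicozzi. Generic mean curvature flow I; generic singularities. \emph{Ann. of Math.} 175, 2012.

\bibitem[CW18]{CW} H.~Chan and J.~Wei. On De Giorgi's conjecture: recent progress and open problems. \emph{Sci. China Math.} 61, 2018.

\bibitem[EH91]{EH} K.~Ecker and G.~Huisken. Interior estimates for hypersurfaces moving by mean curvature. \emph{Invent. Math.} 105, 1991.

\bibitem[HIMW19]{HIMW} D.~Hoffman, T.~Ilmanen, F.~Mart\'in, and B.~White. Graphical translators for mean curvature flow. \emph{Calc. Var. Partial Differential Equations} 58, 2019.

\bibitem[HK17]{HK} R.~Haslhofer and B.~Kleiner. Mean curvature flow of mean convex hypersurfaces. \emph{Comm. Pure Appl. Math.} 70, 2017; arXiv:1304.0926.

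\bibitem[HS99]{HS99} G.~Huisken and C.~Sinestrari. Convexity estimates for mean curvature flow and singularities of mean convex surfaces. \emph{Acta Math.} 183, 1999.

\bibitem[Hui90]{Hui90} G.~Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31, 1990.

\bibitem[Hui93]{Hui93} G.~Huisken. Local and global behaviour of hypersurfaces moving by mean curvature. \emph{Proc. Sympos. Pure Math.} 54, 1993.

\bibitem[Ilm94]{Ilm} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108, 1994.

\bibitem[MP21]{MP} A.~Mramor and A.~Payne. Ancient and eternal solutions to mean curvature flow from minimal surfaces. \emph{Math. Ann.} 380, 2021.

\bibitem[Sim68]{Sim} J.~Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math.} 88, 1968.

\bibitem[SpS21]{SpS} J.~Spruck and L.~Sun. Convexity of 2-convex translating solitons to the mean curvature flow in $\R^{n+1}$. \emph{J. Geom. Anal.} 31, 2021.

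\bibitem[SS81]{SS} R.~Schoen and L.~Simon. Regularity of stable minimal hypersurfaces. \emph{Comm. Pure Appl. Math.} 34, 1981.

\bibitem[SSY75]{SSY} R.~Schoen, L.~Simon, and S.-T. Yau. Curvature estimates for minimal hypersurfaces. \emph{Acta Math.} 134, 1975.

\bibitem[Sto94]{Sto} A.~Stone. A density function and the structure of singularities of the mean curvature flow. \emph{Calc. Var. Partial Differential Equations} 2, 1994.

\bibitem[SX20]{SX} J.~Spruck and L.~Xiao. Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature. \emph{Amer. J. Math.} 142, 2020.

\bibitem[Wan11]{Wan11} X.-J. Wang. Convex solutions to the mean curvature flow. \emph{Ann. of Math.} 173, 2011.

\bibitem[Whi97]{Whi97} B.~White. Stratification of minimal surfaces, mean curvature flows, and harmonic maps. \emph{J. Reine Angew. Math.} 488, 1997.

\bibitem[Whi00]{Whi00} B.~White. The size of the singular set in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.} 13, 2000.

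\bibitem[Whi03]{Whi03} B.~White. The nature of singularities in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem[Whi05]{Whi05} B.~White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.} 161, 2005.

\bibitem[XY23]{XY} J.~Xie and J.~Yu. Convexity of 2-convex translating and expanding solitons to the mean curvature flow in $\R^{n+1}$. \emph{J. Geom. Anal.} 33, 2023.

\end{thebibliography}

\end{document}
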